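# A PTAS for Maximum Weight Independent Set of Pseudo-Disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time approximation scheme (PTAS) for finding a maximum weight family of pairwise disjoint pseudo-disks. Previously, a PTAS was known for unit weights, while for general weights only a constant-factor approximation and quasi-polynomial-time schemes were known. The same algorithm packs weighted balls of arbitrary radii in minor-free metrics. In particular, it gives a PTAS for weighted distance-$\rho$ independent set in planar and minor-free graphs, with no relaxation of $\rho$.

## 1. Introduction

Closed Jordan regions form a family of *pseudo-disks* if any two of their boundaries meet in at most two points. Given weighted pseudo-disks, we want a pairwise disjoint subfamily of maximum weight OPT.

**Previous results.** Chan and Har-Peled [6] gave a local-search PTAS for unit weights in 2009. For general weights they obtained a constant-factor approximation, leaving the existence of a PTAS open. To my knowledge, a constant factor has remained the best polynomial-time guarantee; the same gap between the two cases appears in the recent work [2].

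Quasi-polynomial-time schemes are due to Adamaszek, Har-Peled and Wiese [1] for polygons, and to Bonnet and Chang [3] for all induced-minor-free graphs. Weighted PTASs are known for disks and fat objects [5, 9], and for classes with suitable decompositions of bounded layered tree-independence number [8, 12].

For distance-$\rho$ independent set with $\rho$ in the input, three kinds of schemes are known:

- a quasi-polynomial-time scheme for weighted planar graphs [18];
- a bicriteria PTAS for planar graphs, which relaxes $\rho$ [11];
- a PTAS for minor-free graphs with unit vertex weights [10].

**New results.**

**Theorem 1.** For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm finds, among given weighted pseudo-disks, a pairwise disjoint subfamily of weight at least $(1-\varepsilon)\mathrm{OPT}$.

The input is the arrangement. We use only the list of the $O(n^2)$ distinct sets $\{D:p\in D\}$, for $p\in\mathbb R^2$.

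**Theorem 2.** Fix $h$. There is a deterministic PTAS for choosing a maximum weight vertex-disjoint subfamily from given balls, of arbitrary radii, in a $K_h$-minor-free graph with positive edge lengths. Consequently, there is one for choosing a maximum weight set of vertices at pairwise distance greater than $\rho$, where $\rho$ is part of the input.

The exponent of the running time depends on $\varepsilon$, and the constants are far from practical.

**Approach.** Dallard, Milanič, Munaro and Yang [8] study geometric intersection graphs by bounding the independence number of each intersection of a bag with a layer, and then converting such bounds into clique covers. We use the same measures and obtain analogous bounds, with *weight scales* as the layers.

The components induced by the objects of weight at most $2^j$, over all $j$, are nested, so they define a tree decomposition. Weight scales are not a layering in the sense of [8], since an edge can skip many scales. The proof handles this in three steps.

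1. We delete objects so that each bag meets each layer in $\operatorname{polylog} n$ cliques (Section 4). An object can then be described approximately, within its component, by $O(\log\log n)$ bits.
2. We refine the decomposition so that each bag meets each layer in $O(1)$ objects of a near-optimal solution (Section 5). The refinement depends on that solution, but each refinement step needs only $o(\log n)$ bits of advice, which we enumerate.
3. A dynamic program recovers a near-optimal solution while remembering only $O(1)$ heavier objects at a time (Section 6).

## 2. Tame graphs

We identify vertex sets with the subgraphs they induce. Two sets *touch* if they intersect or are joined by an edge. For $A\subseteq V(G)$, a *connector* for a pair $\{a,b\}\subseteq A$ is a connected set, disjoint from $A$, whose neighbours in $A$ are exactly $a$ and $b$.

Let $\mathcal Q$ be a family of cliques covering $V=V(G)$, and let $d\ge2$ be an integer. The pair $(G,\mathcal Q)$ is *$d$-tame* if the following hold.

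- **(T1)** There are no connected sets $A_i$ $(1\le i\le d)$ and $B_{ij}$ $(1\le i<j\le d)$ such that the $A_i$ are pairwise non-touching, the $B_{ij}$ are pairwise non-touching, and $B_{ij}$ touches $A_l$ exactly when $l\in\{i,j\}$.
- **(T2)** For every $A$, any family of pairwise non-touching connectors realizes at most $d|A|$ distinct pairs.
- **(T3)** If $x\ge0$ and $x(Q)\le1$ for all $Q\in\mathcal Q$, then $\sum_{vy\in E(G)}x_vx_y\le d\,x(V)$.

These properties pass to induced subgraphs.

**Theorem 3.** For fixed $d$, Maximum Weight Independent Set has a deterministic PTAS on $d$-tame pairs $(G,\mathcal Q)$.

*Proof of Theorems 1 and 2 from Theorem 3.* Call the plane, or the minor-free graph, the *host*. Let $G$ be the intersection graph. Let $\mathcal Q$ contain, for each point of the host, the set of objects containing it.

Sets as in (T1), replaced by the unions of their objects, would give a $K_d$ minor in the host. So (T1) holds for large $d$. We next prove:

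$(*)$ For a subfamily $A$, pairwise disjoint path-connected subsets of the host, each meeting exactly two members of $A$, realize at most $d_0|A|$ pairs, where $d_0$ is a constant.

For pseudo-disks we use a theorem of Keszegh [14]: if $A$ is a finite family of pseudo-disks and $\mathcal F$ is another family of pseudo-disks, then the pairs $\{a,b\}$ such that some member of $\mathcal F$ meets exactly $a$ and $b$ in $A$ form a planar graph. In each given set, choose an arc or point meeting both of its members. Thicken these slightly into disjoint Jordan regions. This gives $(*)$ with $d_0=3$.

For balls we contract Voronoi cells, as in [4]. A ball is the smaller member of at most one realized nested pair, so there are at most $|A|$ such pairs and we ignore them. Let ball $a$ have centre $p_a$ and radius $r_a$. Assign each $p\in\bigcup A$ to the ball minimizing $\operatorname{dist}(p,p_a)-r_a$, breaking ties by a fixed order. If $p$ is assigned to $a$, then so is a shortest path from $p$ to $p_a$. Hence the cells are connected.

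Suppose $X$ realizes $\{a,b\}$. If $X$ contains some $p\in a\cap b$, then shortest paths from $p$ to $p_a$ and to $p_b$ stay within the cells of $a$ and $b$. They end in different cells, since the balls are not nested, so the two cells are adjacent. Otherwise $X$ contains a path between the two cells whose interior avoids $\bigcup A$. Thus the realized pairs form a minor of the host. This minor has $O_h(|A|)$ edges, proving $(*)$.

Property (T2) follows directly from $(*)$. For (T3), follow Clarkson and Shor [7] and put each $v$ into $A$ independently with probability $x_v/2$. Fix a common point for each edge $vy$. With probability at least $x_vx_y/8$, the members of $A$ containing that point are exactly $v$ and $y$. Applying $(*)$ to single points gives $\sum x_vx_y\le4d_0\,x(V)$.

For the last assertion of Theorem 2, subdivide the edges at all points at distance exactly $\rho/2$ from an original vertex, and use balls of radius $\rho/2$. ∎

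The rest of the paper proves Theorem 3. Constants in $O(\cdot)$ depend only on $d$ and $\varepsilon$, and logarithms are binary. We assume that $1/\varepsilon\ge2$ is an integer and that $n=|V|$ is sufficiently large; smaller instances are solved exactly. Put
$$s=4d+1,\qquad \gamma=1/(12d^2),\qquad \kappa=1/(8d^4).$$

Let $A$ be an $s$-set disjoint from a set $C$. We say that $C$ *branches on* $A$ if one of the following holds:

- $C$ contains a connector for every pair of $A$;
- $A$ is independent and some vertex of $C$ is adjacent to all of $A$.

**Lemma 4.** Among pairwise non-touching sets, fewer than $s^2$ branch on a given $A$.

*Proof.* Since $\binom s2>ds$, fewer than $\binom s2$ sets are of the first kind, by (T2). Any $s$ sets of the second kind give an induced $K_{s,s}$. Putting $x=1/2$ on it contradicts (T3). ∎

## 3. Three tools

Let $F$ be a graph with positive vertex capacities $c$, let $T\subseteq V(F)$, and let $\sigma>0$. A random path $P$, allowed to be empty, is *spread* if its ends lie in $T$ and $\Pr[v\in P]\le c(v)/\sigma$ for all $v$. Its *segments* are its maximal subpaths outside $T$. Their expected number is at most $c(T)/\sigma$.

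In a rooted tree decomposition of $F-T$, the bags meeting a connected set form a subtree. Touching sets have intersecting subtrees. If two subtrees intersect, one contains the top node of the other.

The first tool combines region growing [13, 16] with the path-sampling argument of Korhonen and Lokshtanov [15].

**Lemma 5 (cut or route).** Suppose $F$ satisfies (T1). Let $\pi$ be a probability distribution on $m$ disjoint cliques in $T$, called *terminals*. In polynomial time we can find one of the following.

**(a)** A set $Z$ with $c(Z)=O(\sigma\log 2m)$ such that each component of $F-Z$ meets terminals of total probability at most $1-\gamma$.

**(b)** An explicit distribution of a spread path $P$ such that, whenever $F-T$ has a tree decomposition with bags of capacity at most $\beta$,
$$\sum_{v\in T}c(v)\Pr[P\text{ meets }N[v]]+\frac{\beta c(T)}{\sigma}\ \ge\ \kappa\sigma. \tag{1}$$

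*Proof.* Give each ordered pair $(\tau,\tau')$ of terminals demand $\pi(\tau)\pi(\tau')$. By linear programming, route as much demand as possible with vertex capacities $c/\sigma$.

Suppose less than $1-3\gamma$ is routed. Duality gives vertex lengths $\lambda\ge0$ with
$$\sum_v\lambda(v)c(v)/\sigma+\mathbb E_{\tau,\tau'}\max\{0,1-\operatorname{dist}_\lambda(\tau,\tau')\}<1-3\gamma. \tag{2}$$
Here the length of a path counts all its vertices.

While some terminal has a remaining vertex, let $\Delta(v)$ be the distance from that terminal in the remaining graph. Define
$$S_r=\{v:\Delta(v)-\lambda(v)\le r<\Delta(v)\},\qquad \operatorname{vol}(r)=\sigma/m+\int_0^r c(S_{r'})\,dr'.$$
Since $\operatorname{vol}\le2\sigma$, some $r\le\gamma/2$ satisfies $c(S_r)=O(\log2m)\operatorname{vol}(r)$. We can find it because $S_r$ changes only $O(|V(F)|)$ times. Add $S_r$ to $Z$, and remove both $S_r$ and the ball $\{\Delta\le r\}$.

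Each step removes its terminal, and its integral is at most the sum of $\lambda c$ over the removed vertices. Hence $c(Z)=O(\sigma\log2m)$. Terminals meeting a common component of $F-Z$ are within distance $\gamma$. If their total probability exceeded $1-\gamma$, the expectation in (2) would exceed $(1-\gamma)^3\ge1-3\gamma$. This proves (a).

Otherwise, draw two independent terminals and let $P$ be a flow path between them. Let $P$ be empty for unrouted demand, which happens with probability at most $3\gamma$. Then $P$ is spread.

Draw independent terminals $\tau_i$ and $\tau_{ij}$ for distinct $i,j\le d$. Sample paths from $\tau_i$ to $\tau_{ij}$ and, for $i<j$, a path $B_{ij}$ from $\tau_{ij}$ to $\tau_{ji}$. There are fewer than $2d^2$ paths, so all are nonempty with probability at least $1/2$.

In that event, two paths whose terminals have disjoint index sets must touch. Otherwise the unions $A_i$ of the paths from $\tau_i$, together with the $B_{ij}$, would violate (T1). Here we use that terminals are cliques. Thus two independent copies of $P$ touch with probability at least $1/(4d^4)=2\kappa$.

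If two copies touch, then either one contains some $v\in T$ and the other meets $N[v]$, or one meets the top bag of a segment of the other. Therefore
$$2\kappa\le2\sum_{v\in T}\frac{c(v)}\sigma\Pr[P\text{ meets }N[v]]+2\,\frac{c(T)}\sigma\,\frac\beta\sigma .$$
This is (1). ∎

**Lemma 6 (nets).** Suppose $F$ satisfies (T2) for all $A\subseteq T$. Fix a tree decomposition of $F-T$, a probability distribution $\nu$ on $T$, and $0<\eta<1$. There is a set $M\subseteq\operatorname{supp}\nu$ of size $O(\eta^{-2})$ with the following property. For all $c,\sigma$ and every spread $P$, if all bags have capacity at most $\beta$, then
$$\sum_v\nu(v)\Pr[P-T\text{ meets }N(v)]\le\Pr[P-T\text{ meets }N(M)]+\frac{\eta\,c(T)+O(\eta^{-6})\beta}{\sigma}.$$

*Proof.* Put $r=\lceil4(d+1)/\eta^2\rceil+2$ and $q=\lceil2r^2/\eta^2\rceil$. Call a connected set $S\subseteq F-T$ *$M$-heavy* if it has no neighbour in $M$ and $\nu(N(S)\cap T)>\eta$.

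It suffices to find $M$, of size at most $r-2$, for which $q$ bags meet all $M$-heavy sets. Indeed, if $P-T$ avoids these bags and $N(M)$, then each segment has a neighbourhood of $\nu$-measure at most $\eta$.

Suppose there is no such $M$. For subtrees of a tree, the packing number equals the hitting number. So for every candidate $M$ we can fix $q$ sets that are $M$-heavy and have disjoint subtrees.

Draw $v_1,\dots,v_r$ independently from $\nu$. For indices $a<b$, consider the $q$ sets fixed for $M=\{v_l:l\ne a,b\}$. Call $\{a,b\}$ *rich* if at least $r^2$ of these sets have both $v_a$ and $v_b$ as neighbours. The expected fraction of such sets is at least $\eta^2$, so each pair is rich with probability at least $\eta^2/2$. Some outcome therefore has at least $\eta^2r(r-1)/4>(d+1)r$ rich pairs.

We can choose one such set for each rich pair so that their subtrees are disjoint. To do so, repeatedly take, among the unserved pairs, an available subtree with deepest top node. It intersects at most one available subtree of any other unserved pair.

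The values of a rich pair occur at no other index. Thus at most $r/2$ rich pairs have $v_a=v_b$. The others give non-touching connectors for more than $dr$ distinct pairs of $\{v_1,\dots,v_r\}$, contradicting (T2). ∎

The third tool is a multiplicative update in the style of Winnow [17]. It plays a role similar to that of round-or-cut in [3], but it also produces a short list.

**Lemma 7 (reweighting).** Let $X$ have at most $n$ elements, with integer weights $1\le u_v\le n^{O(1)}$. Let $O\subseteq X$ be unknown. Suppose we know $\omega$ with $\max\{1,u(O)\}\le\omega\le n^{O(1)}$, and a number $B\ge n^{-O(1)}$. Suppose a polynomial-time procedure, given any positive rational vector $x$, returns one of the following:

- an *answer*, which includes a set $Z\subseteq X$ with $\sum_{v\in Z}u_vx_v\le B$;
- an *objection*, which is an integer vector $0\le f\le u$ with $f\cdot x\ge\max\{1,2f(O)\}$.

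Then in polynomial time we can list $O(1+\omega\log n/B)$ answers, one of which has $u(O\cap Z)\le3B$.

*Proof.* Start with $x_v=1/u(X)$. After an answer, record it and double $x$ on $Z$. After an objection, multiply each $x_v$ by $1-f_v/(2u_v)$. The potential
$$\Phi=\sum_{v\in X}u_vx_v-\sum_{o\in O}u_o\ln x_o$$
is nonnegative and is initially $O(\omega\log n)$.

An answer with $u(O\cap Z)>3B$ lowers $\Phi$ by at least $(3\ln2-1)B>B$. Since $-\ln(1-y/2)\le y\ln2$ on $[0,1]$, an objection lowers it by at least
$$f\cdot x/2-f(O)\ln2\ge(1-\ln2)/2.$$
So a suitable answer occurs within the stated number of answers and $O(\omega\log n)$ objections. Stop when either bound is exceeded. Each step adds $O(\log n)$ bits to each coordinate. ∎

## 4. Preparing the instance

### 4.1 Layers and clique covers

Scale the weights $w$ so that the largest is $n/\varepsilon$, and delete vertices of weight below 1. This loses at most $\varepsilon\,\mathrm{OPT}$. The *level* of $v$ is $j=\lceil\log w(v)\rceil$, and its *rounded weight* is $u_v=2^j$. Thus $w\le u<2w$. Write $V_j$ for the vertices of level $j$ and $V_{\le j}$ for those of level at most $j$. There are $O(\log n)$ nonempty levels.

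Suppose $x$ is supported on $V_j$ and satisfies the hypothesis of (T3). The Motzkin–Straus inequality gives
$$\alpha(V_j)\ge\frac{x(V_j)^2}{\sum_vx_v^2+2\sum_{vy\in E(G)}x_vx_y}\ge\frac{x(V_j)}{2d+1}.$$
By LP duality and greedy set cover, we can therefore partition $V_j$ into $O(\alpha(V_j)\log n)$ subsets of members of $\mathcal Q$. Call these cliques *atoms*, and give each weight $2^j$.

Let $\mu(X)$ be the total weight of the atoms meeting $X$. Every independent subset of $X$ has rounded weight at most $\mu(X)$. Also $\mu(V)=O(\log^2n)\,\mathrm{OPT}$.

Whenever we apply Lemma 7, the unknown set is independent. If $x(Q)>2$ for some $Q\in\mathcal Q$, we object with the indicator vector of $Q$. Otherwise we put $c(v)=u_vx_v$. Then each atom has capacity at most twice its weight, and every set $X$ satisfies
$$\sum_{v\in X}\ \sum_{y\in N[v]\cap X}\frac{c(v)c(y)}{\max\{u_v,u_y\}}\le(4d+2)\,c(X). \tag{3}$$
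To see this, note that (T3) gives $\sum_{v\in X}\sum_{y\in N[v]\cap X}x_vx_y\le(4d+2)x(X)$. Apply this to $\{v\in X:u_v>r\}$ and integrate over $r\ge0$.

Put $t=\lceil\log n\rceil^{12}$.

**Lemma 8.** In polynomial time we can list induced subgraphs such that, in each of them,
$$\mu(C)\le t\,2^j\quad\text{for every $j$ and every component $C$ of }V_{\le j}. \tag{4}$$
One of them loses only $O(\mathrm{OPT}/\log n)$ from the optimum.

*Proof.* Apply Lemma 7 to an optimal solution, with $\omega=u(V)$. Given $x$ with no clique objection, process each level $j$ as follows. While the remaining part of $V_{\le j}$ has a component $C$ violating (4), apply Lemma 5 with $F=T=C$. The terminals are the atoms restricted to $C$, with probabilities proportional to their weights.

By (3), $\sum_{v\in C}c(v)c(N[v]\cap C)=O(\mu(C)^2/t)$. So (1) is impossible when $\sigma$ is a sufficiently large constant times $\mu(C)/\sqrt t$. Delete the cut given by (a).

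Each level needs $O(\log n)$ rounds, and the components in one round meet disjoint sets of atoms. The total deleted capacity is therefore at most
$$B=O(\log^3n)\,\mu(V)/\sqrt t=O(\mathrm{OPT}/\log n).$$
Return the deleted set as the answer. ∎

### 4.2 Blocks and checkpoints

Put
$$z=\lceil\log\log n\rceil,\quad k=z^{100},\quad \ell=\lfloor z/4\rfloor,\quad g=\lceil(s+2)\log(t\log n)\rceil.$$
Note that $\ell<g=O(z)$. We delete two periodic families of levels.

- In every period of $g/\varepsilon$ levels, delete $g$ consecutive levels. The intervals between these gaps are the *blocks*, numbered $1,2,\dots$ from light to heavy.
- Call one residue class modulo $\ell$ the *checkpoints*. Delete each checkpoint level and the $\lceil\log k\rceil$ levels above it.

For some choice of the two offsets, this loses at most $(\varepsilon+o(1))\mathrm{OPT}$. We try all offsets and all graphs from Lemma 8. For the analysis, fix a resulting graph $G$ whose optimum is at least $(1-2\varepsilon-o(1))\mathrm{OPT}$, and restrict the atoms to it.

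Let $\theta_i$ and $\Theta_i$ be the smallest and largest values of $2^j$ over the levels $j$ of block $i$. Then
$$\Theta_{i-1}\le2^{-g}\theta_i,\qquad \Theta_i=2^{g/\varepsilon}\Theta_{i-1}.$$
Let $G_i$ be the graph induced by blocks $1,\dots,i$, and call its components *$i$-components*. By (4), each has $\mu$-value at most $t\Theta_i\le\theta_{i+1}$.

### 4.3 Representatives

The *shadow* $\mathrm{Sh}(v)$ is the union of the atoms, from blocks earlier than that of $v$, which contain a neighbour of $v$.

**Lemma 9.** In polynomial time we can assign to each $v$ of block $i$ a *representative* $\hat v$ in the same atom, so that
$$\mu\bigl(\mathrm{Sh}(v)\,\triangle\,\mathrm{Sh}(\hat v)\bigr)\le\theta_i.$$
Each $i$-component contains only $2^{O(z)}$ representatives of block $i$.

*Proof.* In each atom, greedily choose a maximal set $A$ of vertices whose shadows pairwise differ by more than $\theta_i$ in $\mu$. An $i$-component $C$ has at most $t\Theta_i/\theta_i=2^{O(z)}$ atoms of block $i$. It remains to bound $|A|$.

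Independently in each $(i-1)$-component inside $C$, sample at most one atom. Give each atom probability equal to its weight divided by $t\Theta_{i-1}$. The expected sample size is at most $2^{g/\varepsilon}$. Two given vertices of $A$ are adjacent to the same sampled atoms with probability at most $\exp(-\theta_i/(t\Theta_{i-1}))\le n^{-3}$. So some sample of size $2^{O(z)}$ distinguishes all vertices of $A$.

The sampled atoms are pairwise non-touching. The neighbourhoods of $A$ cannot shatter $\binom s2$ of them, since those atoms would then be connectors for all pairs of some $s$-subset of $A$, contrary to (T2). The Sauer–Shelah lemma gives $|A|=2^{O(z)}$. ∎

A *class* is the set of vertices with a given representative. It is a clique, and we give it the weight of its atom.

### 4.4 Cleaning the optimum

This subsection is used only in the analysis. Let $O$ be an optimal independent set of $G$, and let $Y=O\cup\{\hat o:o\in O\}$. An $i$-component is *bad* if it branches on an $s$-subset of $Y$ drawn from blocks later than $i$. Otherwise it is *good*. We claim that
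$$\sum_i\ \sum_{C\text{ a bad }i\text{-component}}\mu(C)=o(\mathrm{OPT}). \tag{5}$$

Suppose $C$ branches on $A$, and let $y\in A$ have lowest level. Each member of $A$ of level $j$ lies in the component of $V_{\le j}$ containing $y$. That component has at most $t$ atoms of level $j$, and each atom contains at most two vertices of $Y$. Hence there are $O((t\log n)^s)$ possibilities for $A$ given $y$.

By Lemma 4, the bad components associated with $y$ have total $\mu$-value
$$O((t\log n)^s)\sum_i t\Theta_i=O\bigl((t\log n)^s\,t\,2^{-g}\bigr)u_y=o(u_y),$$
where the sum is over blocks earlier than that of $y$. Since $u(Y)\le4\,\mathrm{OPT}$, this proves (5).

Next, an atom in a good $i$-component has fewer than $s^2$ neighbours in $O$ from blocks later than $i$. Indeed, take a minimal subset of the atom that dominates those neighbours. Each of its vertices has a private neighbour among them. If it had $s$ vertices, their pairs would be connectors for the private neighbours. So it has fewer than $s$ vertices. Each of them has fewer than $s$ such neighbours, again because the component is good.

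Remove from $O$ each vertex of block $i$ that lies in a bad $i$-component, for every $i$, and call the result $O'$. By the last paragraph,
$$\sum_{o\in O}u(O'\cap\mathrm{Sh}(o))\le s^2u(O).$$
Also remove every $o$ with $u(O'\cap\mathrm{Sh}(o))>(s^2/\varepsilon)u_o$. This removes rounded weight at most $\varepsilon u(O)$.

From now on, $O$ denotes what remains and $O_i$ denotes its part in block $i$. The set $Y$ and the meaning of "bad" stay unchanged. With $\Lambda=s^2/\varepsilon+1$, Lemma 9 gives
$$w(O)\ge(1-4\varepsilon-o(1))\mathrm{OPT},\qquad u(O\cap\mathrm{Sh}(\hat o))\le\Lambda u_o\quad\text{for all }o\in O. \tag{6}$$

## 5. Decomposing one block

Fix a block $i$, work in $G_i$, and write $\theta=\theta_i=2^{j^-}$. Vertices of block $i$ are *new*, and the others are *old*.

A *region* is a connected set $R$ that contains each old atom either entirely or not at all. Put $\omega(R)=u(O_i\cap R)$. Let $F(R)$ be obtained from $R$ by contracting each old atom to a single vertex, whose capacity is the weight of that atom. This graph satisfies (T1), and it satisfies (T2) for sets of new vertices. Each component of its old part has capacity at most $\theta$.

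A *deletion* removes three kinds of vertices from a region:

- a set $Z'$ of new vertices;
- a union $Z''$ of old atoms;
- old atoms inside the shadows $\mathrm{Sh}(\hat o)$, for $o$ in some set $M\subseteq O_i$ of *marks*.

Its *price* is
$$u(O\cap Z')+\mu(Z'')+\Lambda u(M).$$

The next two algorithms receive advice that may depend on $O$. By Lemma 9, a new class or atom of the current $i$-component can be named with $O(z)$ bits.

**Lemma 10.** Let $R\subseteq V_{\le j}$ be a region with $\omega(R)>k2^j$. With $z^{O(1)}$ bits of advice, we can find in polynomial time a deletion of price $O(\omega(R)/z^3)$, after which each component meets at most a $(1-\gamma)$ fraction of the new atoms meeting $R$.

*Proof.* Let $F=F(R)$, and let $T$ be its set of new vertices. The advice gives the power of two $\omega$ with $\omega(R)\le\omega<2\omega(R)$. Put $\sigma=\omega/z^4$ and $\eta=z^{-13}$. Taking the components of $F-T$ as bags gives a tree decomposition with
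$$\beta=\theta\le2^j\le\omega/k.$$

Apply Lemma 6 with $\nu$ proportional to $u$ on $O\cap T$. It gives $M\subseteq O$ of size $O(z^{26})$. The advice names the representatives of $M$, and we delete their shadows to obtain $F'$. By Lemma 9, the surviving old neighbours of $M$ have total capacity at most $|M|\theta$.

Now apply Lemma 7 on $T$. Besides the clique objections, object with $u$ if $c(T)>2\omega$. Otherwise apply Lemma 5 to $F'$, using the new atoms, restricted to $R$, as equally likely terminals. There are $2^{O(z)}$ of them. So outcome (a) is an answer of capacity at most $B=O(\sigma z)=O(\omega/z^3)$.

We show that outcome (b) yields an objection. Let $\varphi(v)=\Pr[P-T\text{ meets }N(v)]$. By (3),
$$\sum_{v\in T}c(v)\frac{c(N[v]\cap T)}\sigma+\frac{\beta c(T)}\sigma=O(2^j\omega/\sigma)=O(\sigma z^8/k)=o(\sigma).$$
Thus (1) implies $\sum_{v\in T}c(v)\varphi(v)\ge\kappa\sigma/2$. Since $c(T)\le2\omega$, the computable set
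$$T'=\{v\in T:\varphi(v)\ge\kappa/(8z^4)\}$$
has $c(T')\ge\kappa\sigma/4\ge1$. On the other hand, Lemma 6 gives
$$\sum_v\nu(v)\varphi(v)\le\frac{|M|\theta+2\eta\omega+O(z^{78})\theta}{\sigma}=O(z^{-9}).$$
By Markov's inequality, $u(O\cap T')=O(\omega/z^5)=o(\sigma)$. So the restriction of $u$ to $T'$ is an objection.

Lemma 7 lists $O(z^3\log n)$ answers, and another $O(z)$ bits select a suitable one. Its price is at most $4B+\Lambda|M|2^j=O(\omega/z^3)$. ∎

**Lemma 11.** For every fixed $\delta>0$ there is a constant $K$ with the following property. Let $j\ge j^-$ be a checkpoint, and let $R\subseteq V_{\le j}$ be a region with $\omega(R)\le k2^j$. With $o(\log n)$ bits of advice, we can find in polynomial time a deletion of price at most $\delta\omega(R)$ whose remainder $R^*$ satisfies:

1. Each component $C$ of $R^*\cap V_{\le j-\ell}$ has $\omega(C)\le k2^{j-\ell}$.
2. For $j-\ell<h\le j$, each component of $R^*\cap V_{\le h}$ contains at most $K$ vertices of $O\cap V_h$.

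*Proof.* All old vertices have level at most $j-\ell$, because $g>\ell$.

**Step 1: obtain property 1.** Repeatedly apply Lemma 10 to the offending components. The advice names each of them by a new atom that it meets.

There are $O(z)$ rounds, since the number of new atoms met by a component falls geometrically. Each round has at most $2^\ell$ offending components. The total price is $O(\omega(R)/z^2)\le\delta\omega(R)/2$. The advice has length $2^\ell z^{O(1)}=o(\log n)$.

**Step 2: list the relevant classes.** At most $k2^\ell\le\log n$ vertices of $O\cap R$ have level in $(j-\ell,j]$. The advice lists their classes, using $o(\log n)$ bits. Delete all vertices of these levels outside the listed classes, at price zero.

Each listed class contains exactly one vertex of $O$. If no class is listed, we are done. Otherwise the advice also gives the power of two $\omega$ with $\omega(R)\le\omega<2\omega(R)$.

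**Step 3: obtain property 2.** Apply Lemma 7 on the remaining new vertices. In addition to the clique objections, object with the appropriate restriction of $u$ in two cases:

- the new vertices have total capacity greater than $2\omega$;
- the new vertices in some component of the remaining part of $R\cap V_{\le j-\ell}$ have capacity greater than $2k2^{j-\ell}$.

The second objection is valid by Step 1. If there is no objection, we construct an answer as follows.

Let $W$ be a large constant power of two. The constants in $O(\cdot)$ below do not depend on $W$. Process the thresholds $U=2^{j-\ell}W^r$ for $r=1,2,\dots$, until level $j$ is covered. The *group* of $U$ consists of the vertices with rounded weight in $(U/W,U]$. If this group is nonempty, then $U\ge\theta$. Also $U\ge k2^{j-\ell}$, because of the empty levels above the checkpoint $j-\ell$.

At threshold $U$, consider the components of the remaining vertices of rounded weight at most $U$. As long as some component $X$ meets listed classes of the current group of total weight $p>WU$, we cut it as described next.

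*Setting up the cut.* Let $F=F(X)$, and let $T$ be the vertices of $X$ in the current group. Then $c(T)\le2p$.

The graph $F-T$ has a tree decomposition with $\beta\le7U$. To construct it, take its components at thresholds $U/W,U/W^2,\dots,2^{j-\ell}$, and finally the components of its old part. These form a rooted forest under inclusion. Assign each vertex to the last component containing it. Let a bag consist of the vertices assigned to a node and its ancestors.

The groups already processed contribute at most $2W(U/W+U/W^2+\cdots)\le4U$ to a bag. New vertices of level at most $j-\ell$ contribute at most $2k2^{j-\ell}\le2U$. Old vertices contribute at most $\theta\le U$.

For $v\in T$, let $L(v)$ be the capacity of the new vertices in $N[v]\cap X$. Put
$$e=\frac1U\sum_{v\in T}c(v)L(v),\qquad \rho=\lfloor(p/U)^{1/25}\rfloor,\qquad \sigma=\frac{p+e}{\rho},\qquad \eta=\rho^{-3}.$$
The terminals are the listed classes of the group, restricted to $X$, with probabilities proportional to their weights.

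*Claim.* After deleting the shadows of the representatives of some $O(\rho^6)$ of these classes, Lemma 5 must return outcome (a).

To prove this, let $T_0=\{v\in T:L(v)\le\rho^2U\}$. Then $c(T\setminus T_0)\le e/\rho^2\le\sigma/\rho$. Apply Lemma 6 with $\nu$ proportional to $c$ on $T_0$, obtaining a set $M_0$ of size $O(\rho^6)$. If $T_0$ is empty, take $M_0=\varnothing$.

Delete $\mathrm{Sh}(\hat v)$ for all $v\in M_0$. The surviving neighbours of $M_0$ outside $T$ have capacity at most $|M_0|(\rho^2U+\theta)=O(\rho^8U)$. In outcome (b), inequality (1) and Lemma 6 would give
$$\kappa\sigma\le\frac\sigma\rho+\frac{eU}\sigma+2p\,\frac{O(\rho^8U)+2\eta p+O(\rho^{18}U)}\sigma+\frac{14pU}\sigma .$$
The first three terms account, respectively, for $T\setminus T_0$, for neighbours inside $T$, and for neighbours of $T_0$ outside $T$.

Since $U\le p/\rho^{25}$ and $p,e\le\rho\sigma$, the right side is $O(\sigma/\rho)$. As $\rho\ge\lfloor W^{1/25}\rfloor$, this is impossible for large $W$. The claim follows.

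*Making the cut.* Try all sets of classes of the size allowed by the claim until outcome (a) occurs. There are at most $2^{\log n}=n$ such sets. Delete the corresponding shadows and the cut $Z$ from $X$. The marks $M$ are the vertices of $O$ in the chosen classes.

There are at most $Wp/U\le(p/U)^2$ terminals. Therefore
$$c(Z)+\Lambda u(M)=O(\sigma\log\rho+\rho^6U)=O\bigl((p+e)\rho^{-1/2}\bigr).$$

*Summing over all cuts.* Charge this amount, at rate $O(\rho^{-1/2})$, to the class weights that make up $p$ and to the terms $c(v)c(y)/U$ that make up $e$.

A given class, or ordered pair $(v,y)$, is charged at only one threshold. It is charged there by nested components whose values of $p$ fall by a factor $1-\gamma$ at each step and stay above $WU$. Its total rate is therefore $O(W^{-1/50})$.

The listed classes have total weight at most $\omega$. The pair terms sum to $O(\omega)$ by (3), because $U\ge\max\{u_v,u_y\}$. Hence the sum of $c(Z)+\Lambda u(M)$ over all cuts is at most a known bound
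$$B=O(W^{-1/50})\,\omega.$$

The whole sequence of cuts is our answer. Lemma 7, together with $O(z)$ further bits of advice, gives an answer of price at most $4B$. Choose $W$ so that $4B\le\delta\omega(R)/2$.

At the end, each component at threshold $U$ meets at most $W^2$ classes of its group. So property 2 holds with $K=W^2$. ∎

Let $j^+$ be the first checkpoint with $2^{j^+}\ge t\Theta_i$.

**Proposition 12.** In polynomial time we can compute a family $\mathcal R_i$ of vertex sets for which there exists a rooted forest with the following properties. Here $K$ is a constant.

1. The nodes are pairs $(j,D)$, where $j^--1\le j\le j^+$ and $D\in\mathcal R_i$. The roots are the pairs $(j^+,C)$ for the $i$-components $C$.
2. Each node $(j,D)$ with $j\ge j^-$ has a subset $D^*\subseteq D$ in $\mathcal R_i$ with $|O\cap D^*\cap V_j|\le K$. Its children are the pairs $(j-1,D')$ for the components $D'$ of $D^*\cap V_{\le j-1}$.
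3. The union of all sets $D\setminus D^*$ is contained in $Z_i'\cup Z_i''\cup\bigcup_{o\in M_i}\mathrm{Sh}(\hat o)$, where $Z_i'$ is new, $Z_i''$ is old, $M_i\subseteq O_i$, and
$$u(O\cap Z_i')+\mu(Z_i'')+\Lambda u(M_i)\le\varepsilon u(O_i). \tag{7}$$

*Proof.* The number of checkpoints in $[j^-,j^+]$ is at most a constant $m_0$, because $j^+-j^-=O(z)$. Apply Lemma 11 with $\delta=\varepsilon/m_0$ to each $i$-component at checkpoint $j^+$. Its hypothesis holds by (4). Recurse on the components of $R^*\cap V_{\le j-\ell}$ as long as $j-\ell\ge j^-$.

At a checkpoint take $D^*=R^*$. The bound by $K$ holds there because that level is empty. At other levels take $D^*=D$. The regions treated at one checkpoint are disjoint, so the total price satisfies (7).

The algorithm tries every advice string at every call, abandoning any run that exceeds the time bound. It puts into $\mathcal R_i$ all $i$-components, all resulting sets $R^*$, and all components of the sets $R^*\cap V_{\le h}$. The recursion has constant depth and polynomial branching. ∎

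## 6. The dynamic program

Fix the forests and marks of Proposition 12 for all blocks. The algorithm knows only the families $\mathcal R_i$.

### 6.1 Tables between blocks

An *obstacle* for block $i$ is a set $N(v)$ or $\mathrm{Sh}(v)$, where $v$ lies in a later block. A *cell* of block $i$ is a component of an $i$-component after removing at most $2s$ obstacles. There are polynomially many cells. Processing the blocks from light to heavy, we will store an independent set $\mathrm{sol}(H)\subseteq H$ for every cell $H$.

For the analysis, the *true obstacles* for block $i$ are the sets $N(o)$ with $o\in O_{i'}$ and the sets $\mathrm{Sh}(\hat o)$ with $o\in M_{i'}$, over all $i'>i$.

**Lemma 13.** If $C$ is a good $i$-component, then every component $H$ obtained by removing any collection of true obstacles from $C$ is a cell.

*Proof.* Take a minimal subcollection covering the neighbours of $H$ in $C\setminus H$. Each of its obstacles contains such a neighbour $y$ that lies in no other obstacle of the subcollection.

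Suppose $s$ of the obstacles have the form $N(o)$. Adding any two of their private vertices $y$ to $H$ gives a connector for the corresponding pair, so $C$ is bad. If $s$ of them have the form $\mathrm{Sh}(\hat o)$, add the atoms of the two private vertices instead, with the same conclusion. Hence fewer than $2s$ obstacles suffice. ∎

The *true cells* of block $i$ are obtained by removing all true obstacles from the good $i$-components. Define
$$J_i=\bigcup_{H\text{ a true cell of block }i}\mathrm{sol}(H),\qquad J_0=\varnothing.$$
The set $J_i$ is independent and avoids every true obstacle for block $i$. The algorithm does not know $J_i$, but it can match its weight inside any given set.

**Lemma 14.** From the table for block $i$ and any set $S$, we can compute in polynomial time an independent set $\mathrm{Ext}_i(S)\subseteq S$ of weight at least $w(J_i\cap S)$.

*Proof.* Process the cells $H$ in order of size. Let $\mathrm{best}(H)$ be the heaviest of the following sets:

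- $\mathrm{sol}(H)\cap S$;
- for each obstacle $\Omega$ meeting $H$, the union of $\mathrm{best}(H')$ over those components $H'$ of $H\setminus\Omega$ that are cells.

Return the union of $\mathrm{best}(C)$ over all $i$-components $C$. By Lemma 13, removing true obstacles one at a time from a good component is an allowed sequence of choices. It ends at the true cells. ∎

Put $\mathrm{Ext}_0(S)=\varnothing$.

### 6.2 Computing the table for block $i$

Choose a constant integer $b$ so large that, with $K'=s+K(b+1)$,
$$(K')^s s^2K\,2^{-b}\le\varepsilon. \tag{8}$$
A *state* is a pair $(j,S)$ with $j^--1\le j\le j^+$, where $S$ is a component of $(H\cap D)\setminus N(A)$ for some cell $H$, some $D\in\mathcal R_i$, and some set $A$ of at most $K'$ vertices.

At the bottom, put $\mathrm{sol}(j^--1,S)=\mathrm{Ext}_{i-1}(S)$. For $j\ge j^-$, try every $D^*\in\mathcal R_i$ and every independent set $I\subseteq S\cap D^*\cap V_j$ of size at most $K$. Form the set
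$$I\ \cup\ \bigcup_{S'}\mathrm{sol}(j-1,S'),$$
where $S'$ ranges over the components of $(S\cap D^*\cap V_{\le j-1})\setminus N(I)$ for which $(j-1,S')$ is a state. Let $\mathrm{sol}(j,S)$ be the heaviest such set. Finally, put $\mathrm{sol}(H)=\mathrm{sol}(j^+,H)$.

Every stored set is independent. There are polynomially many states and choices, and $\mathrm{Ext}_{i-1}$ only reads an already stored table. So the total running time over all blocks is polynomial.

### 6.3 Approximation guarantee

We describe one allowed sequence of choices for each true cell $H$. Each visited state $(j,S)$ comes with a forest node $(j,D)$ and a set $A\subseteq O_i$ of vertices of level greater than $j$. We maintain that $A$ is minimal subject to $S$ being a component of $(H\cap D)\setminus N(A)$. We start with $S=H$, the root containing $H$, and $A=\varnothing$.

At each visit use the node's set $D^*$. Call the visit *blocked* if at least $s$ vertices of $A$ have level greater than $j+b$.

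- At a blocked visit, choose $I=\varnothing$. The vertices of $O\cap S\cap D^*\cap V_j$ are then *skipped*.
- At any other visit, choose $I=O\cap S\cap D^*\cap V_j$.

Each resulting $S'$ lies in a child $(j-1,D')$ and is a component of $(H\cap D')\setminus N(A\cup I)$. Give it a minimal subset of $A\cup I$ with this property.

Each level contributes at most $K$ vertices to $A$. So an unblocked visit has $|A\cup I|\le K'$, while a blocked visit adds nothing. Hence all visited pairs are states.

**Skipped vertices have small weight.** Consider a blocked visit. By minimality, for each $a\in A$ there is a vertex of $H\cap D$ adjacent to $S$ and to $a$, but to no other vertex of $A$. Thus $D$ branches on an $s$-set $A'\subseteq A$ whose levels all exceed $j+b$.

Let $o$ be a vertex of lowest level in $A'$. It was selected at a unique earlier visit, and $A'$ is contained in the set $A\cup I$ of that visit. So there are at most $(K')^s$ possibilities for $A'$ given $o$.

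The forest nodes of one level are pairwise non-touching. By Lemma 4, fewer than $s^2$ nodes of level $j$ branch on $A'$, and each accounts for at most $K$ skipped vertices. The relevant levels satisfy $2^j<2^{-b}u_o$, so their values $2^j$ sum to at most $2^{-b}u_o$. By (8), the skipped vertices have total rounded weight at most $\varepsilon u(O_i)$.

**Accounting for the remaining vertices.** The set $O_i\cup J_{i-1}$ is independent. Consider one of its vertices that lies in a true cell and in no set $D\setminus D^*$. It is selected, or it is skipped, or it belongs to $J_{i-1}$ and reaches a bottom state. In the last case Lemma 14 accounts for its weight.

The set $J_{i-1}$ avoids all true obstacles for block $i$, and it also avoids $\mathrm{Sh}(\hat o)$ for $o\in M_i$. The set $O_i$ avoids all true obstacles of the form $N(o)$. Write
$$\Sigma=\bigcup_{i'}\ \bigcup_{o\in M_{i'}}\mathrm{Sh}(\hat o),$$
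and let $\mathrm{bad}_i$ be the total $\mu$-value of the bad $i$-components. We obtain
$$w(J_i)\ge w(J_{i-1})+w(O_i)-\mathrm{bad}_i-u(O_i\cap\Sigma)-u(O\cap Z_i')-\mu(Z_i'')-\varepsilon u(O_i).$$

By (6), $u(O\cap\Sigma)\le\sum_i\Lambda u(M_i)$. Summing over the blocks and using (5) and (7), the last set $J=J_i$ satisfies
$$w(J)\ge w(O)-2\varepsilon u(O)-o(\mathrm{OPT})\ge(1-8\varepsilon-o(1))\,\mathrm{OPT}.$$

The last block has no obstacles and no bad components. So $J$ is the union of $\mathrm{sol}(C)$ over the components $C$ of $G$, and the algorithm can output it. We return the best output over the choices made in Section 4. For large $n$ its weight is at least $(1-9\varepsilon)\mathrm{OPT}$. Rescaling $\varepsilon$ proves Theorem 3, and hence Theorems 1 and 2. ∎
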